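\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Af}{\mathbb A}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\Sph}{\mathbb S}
\newcommand{\one}{\mathbf 1}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\SHf}{\mathrm{SH}^{\mathrm{fin}}}
\newcommand{\SSF}{\mathrm{SSF}}
\newcommand{\Be}{\mathrm{Be}}
\newcommand{\Sp}{\Sigma^{\infty}_+}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\N}{\mathcal N}
\newcommand{\Q}{\mathcal Q}
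\newcommand{\T}{\mathcal T}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\tcof}{tcof}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator*{\colim}{colim}

\title{Monodromy at infinity of polynomial maps, ideal classes and motivic spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
With the help of motivic homotopy theory, we determine, up to suspension, all geometric monodromies at infinity of polynomial maps $\CC^n\to\CC$. Besides the monodromy theorem there is exactly one further restriction, which takes values in ideal class groups of cyclotomic fields. We also determine all integral monodromy representations of polynomial maps whose rationalization has finite image.
\end{abstract}

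\section{Introduction}

A non-constant polynomial $f\colon\CC^n\to\CC$ is a locally trivial fibration outside its finite set $B_f\subset\CC$ of bifurcation points. Since the work of Broughton \cite{Broughton}, much of the study of $f$ has centered on its generic fiber $F$ and the representations
\begin{equation}
\Psi_j\colon\pi_1(\CC\setminus B_f)\longrightarrow\mathrm{Aut}(H_j(F;\ZZ)).
\end{equation}
A large circle defines the geometric monodromy at infinity $\Phi_f^\infty\colon F\to F$, and a small circle around $b\in\CC$ defines $\Phi_f^b$. For polynomials which are non-degenerate at infinity, Libgober--Sperber \cite{L-S} expressed the zeta function of $\Phi_f^\infty$ by the Newton polyhedron. Matsui--Takeuchi \cite{M-T} extended the formula to non-convenient polynomials and to $\Phi_f^b$, and Jordan normal forms were found in \cite{M-T-2} and \cite{T-T}. For arbitrary polynomials, one has mainly restrictions. The eigenvalues of $\Phi_f^\infty$ are roots of unity by the monodromy theorem, the sizes of its Jordan blocks are bounded (Dimca--Saito \cite{D-S}), and $H_j(F;\ZZ)$ is a direct sum of groups of vanishing cycles (\cite{Broughton}, Neumann--Norbury \cite{N-N}, Dimca--N\'emethi \cite{D-N}). As the introduction of \cite{M-T} stresses, the general nature of the $\Psi_j$ is poorly understood. The purpose of this paper is to decide which monodromies exist, with no hypothesis on $f$ and no bound on $n$.

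To describe the answer, regard $H_j(F;\ZZ)$ as a $\ZZ[t]$-module through $\Phi_f^\infty$, and write the zeta function as $\prod_m(1-t^m)^{a_m}$. We first lift this expression to an identity
\begin{equation}\label{eq:intro}
\sum_j(-1)^j[H_j(F;\ZZ)]=\sum_m a_m\,[\ZZ[t]/(t^m-1)]
\end{equation}
in the Grothendieck group of integral quasi-unipotent automorphisms (Theorem \ref{thm:nec}). This is a real restriction. Its failure is measured in the group
\begin{equation}\label{eq:ssf}
\SSF\simeq\bigoplus_{d\ge1}\Cl\bigl(\ZZ[e^{2\pi i/d},1/d]\bigr),
\end{equation}
which Franks--Shub \cite{F-S} introduced in the study of Morse--Smale diffeomorphisms and Lenstra \cite{Lenstra} computed. Our main result is that there is nothing more (Theorem \ref{thm:main}). \emph{A self-equivalence of a finite complex becomes, after suspension, the monodromy at infinity of a polynomial if and only if its eigenvalues on homology are roots of unity and its class in $\SSF$ is zero.} For example, the total reduced homology of $F$ can be $\ZZ/47$ with monodromy $-1$, or $\ZZ/(2^{23}-1)$ with monodromy $2$, but it cannot be $\ZZ/47$ with monodromy $2$. In the last section we treat the whole representation $\Psi_j$. We show that an integral representation of a free group, with finite image over $\QQ$, comes from a polynomial if and only if it has a decomposition of the type given by vanishing cycles (Theorem \ref{thm:finite}). In both theorems, polynomials of degree at most three suffice.

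The closest earlier results that we know concern Milnor fibers. Cohen--Denham--Suciu \cite{CDS} produced $p$-torsion in their homology for each prime $p$. Fern\'andez de Bobadilla \cite{FdB} realized the complement of any analytic germ as a Milnor fiber with trivial monodromy. These constructions do not prescribe the monodromy. Our proof of \eqref{eq:intro} is an integral version of A'Campo's computation \cite{ACampo}, and the main work lies in the converse. It has two steps. In Section \ref{sec:3} we turn any finite motivic spectrum over the affine line into a polynomial. Here we use the Cayley trick (see \cite{DMSS}) and deformation to the normal cone, which Asok--Dubouloz--\O stv\ae r \cite{ADO} used to build smooth models of suspensions. It then remains to find a motivic spectrum with prescribed Betti realization. Over $\QQ$ this is explicit. We correct the error, which is torsion, by combining theorems of Levine \cite{Levine}, Ayoub \cite{Ayoub-2} and Thomason \cite{Thomason}. The questions which this method leaves open are listed in Remark \ref{rem:open}.

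\section{Preliminary definitions and results}\label{sec:2}

In this section we fix notation and state the results that we quote. Varieties are complex, and may be disconnected or empty. We work in stable $\infty$-categories, and write $[\,\cdot\,,\cdot\,]$ for homotopy classes of maps and $\Sph$ for the sphere spectrum. An object is \emph{torsion} if its identity is killed by a positive integer. The cofiber of a map between torsion objects is torsion.

\begin{dfn}
Let $\N$ be the abelian category of $\ZZ[t]$-modules which are finitely generated over $\ZZ$ and killed by a power of $t^m-1$ for some $m\ge1$. Set $P_m=\ZZ[t]/(t^m-1)$ and
\[
\SSF:=K_0(\N)/\langle[P_m]\mid m\ge1\rangle .
\]
For a bounded graded object $H_*$ of $\N$, let $\sigma(H_*)\in\SSF$ be the class of $\sum_j(-1)^j[H_j]$.
\end{dfn}

A finitely generated abelian group with an automorphism $t$ lies in $\N$ exactly when the eigenvalues of $t$ are roots of unity. The classes $[P_m\otimes\QQ]$ are linearly independent, as their characteristic polynomials show. The isomorphism \eqref{eq:ssf} will not be needed in the proofs. Let $\N_{\rm fin}\subset\N$ consist of the finite modules.

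\begin{lem}\label{lem:K}
The kernel of $K_0(\N_{\rm fin})\to K_0(\N)$ is generated by the classes $[P_m/bP_m]$, where $m\ge1$ and $b\in P_m$ is not a zero divisor.
\end{lem}

\begin{proof}
The quotient $\N/\N_{\rm fin}$ is the corresponding category $\N_\QQ$ of $\QQ[t]$-modules. By localization \cite{Quillen}, the kernel is the image of $K_1(\N_\QQ)$. By d\'evissage this group is $\bigoplus_d\QQ(e^{2\pi i/d})^*$. It is therefore generated by the automorphisms $b$ of $P_m\otimes\QQ=\prod_{d\mid m}\QQ(e^{2\pi i/d})$ with $b\in P_m$. The boundary of such an automorphism is $\pm[P_m/bP_m]$.
\end{proof}

\begin{thm}[{\cite[Theorem 2.1]{Thomason}}]\label{thm:Tho}
Let $\A$ be a strictly full triangulated subcategory of an essentially small triangulated category $\mathcal C$. Assume that every object of $\mathcal C$ is a retract of an object of $\A$. Then $K\in\mathcal C$ lies in $\A$ if and only if $[K]$ is in the image of $K_0(\A)\to K_0(\mathcal C)$. In particular, $K\oplus\Sigma^NK\in\A$ for odd $N$.
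\end{thm}

Let $U\subset\CC$ be the complement of $r$ points. Since $U$ is homotopy equivalent to a wedge of $r$ circles, a local system of spectra on $U$ is given, up to equivalence, by a spectrum $Y$ and arbitrary homotopy classes of self-equivalences $T_1,\dots,T_r$. The mapping spectrum between two local systems is the fiber of
\begin{equation}\label{eq:map}
\Map(Y,Y')\longrightarrow\bigoplus_{i=1}^r\Map(Y,Y'),\qquad g\longmapsto(T_i'g-gT_i)_i .
\end{equation}
Hence a map of stalks which commutes with the $T_i$ up to homotopy comes from a map of local systems. Also, a local system whose stalk is a finite spectrum is a compact object in the category of local systems.

We denote by $\D(U)$ the category of sheaves of spectra on $U$ which are locally constant outside a finite set and whose stalks are finite spectra. Its mapping spectra are finite limits of mapping spectra between stalks. Thus $[\Y_\QQ,\Y'_\QQ]=[\Y,\Y']\otimes\QQ$, and $\Y\in\D(U)$ is torsion if and only if $\Y_\QQ=0$.

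For the map $p$ from $\CC$ to a point, the functor $p^*$ has the left adjoint $p_\sharp\simeq\Sigma^2R\varGamma_c$. If $j\colon U\to\CC$ is the inclusion and $Y$ is a local system on $U$, then
\begin{equation}\label{eq:coinv}
p_\sharp j_!Y\simeq\cof\Bigl((T_i-1)_i\colon\bigoplus_{i=1}^rY\to Y\Bigr).
\end{equation}
For $\Y\in\D(\CC)$ we set
\begin{equation}
\Theta(\Y):=\cof(\Y\to p^*p_\sharp\Y).
\end{equation}

Next let $\SH(U)$ be the motivic stable homotopy category over $U$ (\cite{M-V}, \cite{Voevodsky}), with unit $\one$. We use the twist $X(q)=(\Sigma^{-1}\Gm)^{\wedge q}\wedge X$. Let $\SHf(U)$ be the smallest strictly full stable subcategory containing the objects $\Sp V(q)$, where $V$ is affine and smooth over $U$ and $q\in\ZZ$. The compact objects of $\SH(U)$ are the retracts of objects of $\SHf(U)$.

\begin{thm}[\cite{Ayoub-1}, \cite{Ayoub-2}]\label{thm:Ay}
The six operations preserve compact motivic spectra over quasi-projective varieties. There is a symmetric monoidal, colimit preserving Betti realization $\Be$ from motivic spectra to sheaves of spectra. It commutes with inverse images and with their left adjoints along smooth maps, and on compact objects it commutes with the six operations.
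\end{thm}

We have $\Be(X(q))\simeq\Be(X)$ and $\Be(\SHf(U))\subset\D(U)$. Where $V\to U$ is a locally trivial fibration, $\Be(\Sp V)$ is the local system formed by the suspension spectra of the fibers. An object of $\SH({\rm Spec}\,\CC)$ is \emph{effective} if it lies in the localizing subcategory generated by the untwisted objects $\Sp V$.

\begin{thm}[\cite{Levine}]\label{thm:Le}
If $Z\in\SH({\rm Spec}\,\CC)$ is effective and torsion, then $[\one,Z]\to\pi_0\Be(Z)$ is bijective.
\end{thm}

\section{Polynomial maps and motivic spectra}\label{sec:3}

In this section we construct polynomials from motivic spectra, and motivic spectra from torsion sheaves. For a non-constant polynomial $f$, let $\mathbf F_f$ be the local system on $\CC\setminus B_f$ whose stalk at $c$ is the reduced suspension spectrum $\fib(\Sp f^{-1}(c)\to\Sph)$.

\begin{thm}\label{thm:real}
Let $X\in\SHf(\Af^1)$. For every sufficiently large $k$ there is a polynomial $f$ of degree at most $3$, with simply connected generic fiber, such that
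\[
\mathbf F_f\simeq\Sigma^k\Theta(\Be X)
\]
outside a finite subset of $\CC$.
\end{thm}

The proof needs three lemmas. By a \emph{cube} we mean a diagram $(V_I)_{I\subset P}$, where $P$ is a finite set, with maps $V_I\to V_J$ for $J\subset I$. In a stable category, its total cofiber is $\tcof V_I=\cof(\colim_{I\ne\emptyset}V_I\to V_\emptyset)$.

\begin{lem}\label{lem:cube}
There are integers $a,q$ and a cube $(V_I)$ of smooth affine $\Af^1$-schemes with $X\simeq\Sigma^a(\tcof\Sp V_I)(q)$.
\end{lem}

\begin{proof}
Call a presheaf of spaces on smooth affine $\Af^1$-schemes \emph{finite} if it is built by finitely many cell attachments along maps $\partial\Delta^n\times V\to\Delta^n\times V$. Finite presheaves are compact, and are closed under finite colimits and finite products.

We first show that $X\simeq\Sigma^a\Sigma^\infty\X(q)$ for a finite pointed presheaf $\X$. It suffices to see that the objects of this form are closed under cofibers. After smashing the presheaves with spheres, two such objects have the same $a$ and $q$, so consider a map $\Sigma^\infty\X\to\Sigma^\infty\X'$. After smashing with a power of $S^1\wedge\Gm$, it comes from a map of $\X$ to the motivic localization of $\X'$ (\cite[Theorem 5.2]{Voevodsky}). This localization inverts $\Af^1$-projections and imposes excision for affine Nisnevich squares (\cite{AHW}), so it is generated by maps between finite presheaves. By the small object argument, the localization of $\X'$ is a filtered colimit of finite pointed presheaves motivically equivalent to $\X'$. Our map factors through one of them, and its cofiber is then finite.

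Next we show that a finite presheaf is the colimit of a diagram $(V_p)_{p\in P}$ of representables over a finite poset $P$. Assume this for $\X$, and attach a cell along $\partial\Delta^n\to\X(V)$. The space $\X(V)$ is the nerve of the poset of pairs $(p,\,V\to V_p)$. By simplicial approximation, the attaching map comes from an order preserving map $x\mapsto(p(x),\,V\to V_{p(x)})$ on the face poset $Q$ of a triangulation of $\partial\Delta^n$. Order $P\sqcup Q\sqcup\{*\}$ by adding the relations $x<*$, and $x<p$ for $p\ge p(x)$, where $x\in Q$. Place $V$ at every point of $Q\sqcup\{*\}$. The nerve of this poset is the union of the nerves of $P\sqcup Q$ and $Q\sqcup\{*\}$ along that of $Q$, and $P$ is cofinal in $P\sqcup Q$. So the colimit of the new diagram is the required pushout.

Finally set $V_\emptyset=\Af^1$. For $\emptyset\ne I\subset P$, set $V_I=V_{\min I}$ if $I$ is a chain, and $V_I=\emptyset$ otherwise. The map $I\mapsto\min I$ from chains to $P$ is cofinal. Hence $\tcof\Sp V_I\simeq\cof(\Sp\X\to\one)\simeq\Sigma\Sigma^\infty\X$.
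\end{proof}

Fix a non-empty finite set $B\subset\CC$ and put $\Lambda=\CC\setminus B$. For $c\in\Lambda$ let $O_c$ be the open disk with center $c$ and radius ${\rm dist}(c,B)$. For a smooth affine variety $W$ with a regular function $h$, set
\[
W_\Lambda:=\{(w,c)\in W\times\Lambda\mid h(w)\in O_c\}.
\]
Pull back the open inclusion $W_\Lambda\subset W\times\Lambda$ to the universal covering of $\Lambda$, apply $\Sp$, and take the cofiber. The result is a spectrum with an action of $\pi_1(\Lambda)$. We regard it as a local system $E(W,h)$ on $\Lambda$. It is functorial in $(W,h)$, and has the following properties.
\begin{enumerate}
\item[(a)] If $h$ is a locally trivial fibration over $\Lambda$, then $E(W,h)$ is naturally the local system $c\mapsto\cof(\Sp h^{-1}(c)\to\Sp W)$.
\item[(b)] $E(W,h)$ is unchanged when $W$ is replaced by a vector bundle over $W$.
\item[(c)] $E(W\times\Af^1,h+v)=0$, where $v$ is the coordinate of $\Af^1$.
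\end{enumerate}
All three follow from the fact that an open subset of a vector bundle whose fibers are convex is homotopy equivalent to its image in the base. For (a), apply this to $W_\Lambda\to h^{-1}(\Lambda)$, which has the section $w\mapsto(w,h(w))$ over $\Lambda$.

Let $V\subset W$ be a smooth closed subvariety with ideal $\mathfrak a$. Its deformation space
\[
D(V,W):={\rm Spec}\ \mathcal O(W)[v,\ v^{-1}\mathfrak a]
\]
is smooth and affine, and is functorial for commutative squares of closed embeddings. The function $v$ is a submersion on it. The map $D(V,W)\to W\times\Af^1$ is an isomorphism over $\{v\ne0\}$, and the fiber $\{v=0\}$ is the normal bundle $N$ of $V$.

\begin{lem}\label{lem:cone}
There is an equivalence, natural in $(V\subset W,h)$,
\[
E(D(V,W),h+v)\simeq\Sigma\cof\bigl(E(V,h)\to E(W,h)\bigr).
\]
\end{lem}

\begin{proof}
Let $M$ be a manifold with a function $v\colon M\to\CC$ which is submersive along $M_0=v^{-1}(0)$. There is a Thom equivalence
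\[
\cof(\Sp(M\setminus M_0)\to\Sp M)\simeq\Sigma^2\Sp M_0 .
\]
It is natural for all maps commuting with $v$. Indeed, it is obtained by comparing the fibers $s=1$ and $s=0$ of $\{(x,s,z)\in M\times\RR\times\CC\mid v(x)=sz\}$, relative to $\{z\ne0\}$.

Apply this to the manifolds which define $E$ for $D(V,W)$ and for $W\times\Af^1$. We obtain a map of cofiber sequences
\[
\begin{array}{ccccc}
E(W\times\Gm,h+v)&\to&E(D(V,W),h+v)&\to&\Sigma^2E(N,h)\\
\|&&\downarrow&&\downarrow\\
E(W\times\Gm,h+v)&\to&E(W\times\Af^1,h+v)&\to&\Sigma^2E(W,h).
\end{array}
\]
The right vertical arrow is induced by $N\to V\subset W$. Now use (b) and (c).
\end{proof}

\begin{lem}\label{lem:Cayley}
Let $W=\{g_1=\dots=g_l=0\}\subset\CC^N$ be smooth of codimension $e\ge2$, with topologically trivial normal bundle. Let $h$ be a polynomial on $\CC^N$, and set
\[
f(x,y)=h(x)+\sum_{i=1}^ly_ig_i(x).
\]
Then $E(\CC^{N+l},f)\simeq\Sigma^{2e}E(W,h)$, and the generic fiber of $f$ is simply connected.
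\end{lem}

\begin{proof}
The projection $(\CC^{N+l})_\Lambda\to\CC^N\times\Lambda$ has convex fibers, because $f$ is affine in $y$. Its image is the complement of the closed set $(W\times\Lambda)\setminus W_\Lambda$. By excision we may replace $\CC^N$ by a tubular neighborhood $W\times\CC^e$. The pair which defines $E(\CC^{N+l},f)$ then becomes the product of pairs
\[
(W\times\Lambda,W_\Lambda)\times(\CC^e,\CC^e\setminus\{0\}).
\]
This proves the first assertion. For the second, choose $B\supset B_f$. The same projection shows that $f^{-1}(c)\simeq f^{-1}(O_c)$ is homotopy equivalent to the complement in $\CC^N$ of a closed subset of $W$. Since $W$ has real codimension at least $4$, this complement is simply connected.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:real}]
Take the cube of Lemma \ref{lem:cube}, with its structure maps $h_I\colon V_I\to\Af^1$.

Any cube of smooth affine varieties with compatible functions can be replaced by a cube of closed embeddings. To do so, embed each $V_I$ in an affine space $A_I$ and set
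\[
V_I'=\Bigl\{(x_J)\in\prod_{J\subset P}A_J\ \Big|\ x_I\in V_I,\ x_J\text{ is the image of }x_I\text{ for all }J\subset I\Bigr\}.
\]
Then $V_I'\subset V_J'$ for $J\subset I$. The projections $V_I'\to V_I$ are trivial vector bundles and form a map of cubes, so they do not change $E$.

Apply $D(\,\cdot\,,\cdot\,)$ to all edges of $(V_I')$ in one direction. We get a cube of one dimension less. By Lemma \ref{lem:cone}, the total cofiber of $E$ is suspended once. Repeating both steps $|P|$ times, we obtain a single pair $(W,h)$, independent of $B$, with
\begin{equation}\label{eq:W}
E(W,h)\simeq\Sigma^{|P|}\tcof E(V_I,h_I).
\end{equation}
Lemma \ref{lem:cone} for $\emptyset\subset W$ allows us to add one more suspension if we wish.

Since $W$ is affine, its tangent bundle is a direct summand of a trivial bundle. Replacing $W$ by the total space of a complement, we may assume that its tangent bundle is trivial. By adding monomials as new coordinates, we can embed $W$ in $\CC^N$ so that it is cut out by equations of degree at most $2$ and $h$ is linear. Its normal bundle is stably trivial, hence trivial for all large $N$. Lemma \ref{lem:Cayley} now gives a polynomial $f$ of degree at most $3$ with simply connected generic fiber.

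Choose $B$ so that $f$ and all $h_I$ are locally trivial fibrations over $\Lambda$. By (a) we have $E(\CC^{N+l},f)\simeq\Sigma\mathbf F_f$. Since $p_\sharp\Be(\Sp V_I)$ is the suspension spectrum of $V_I(\CC)$, property (a) also gives $E(V_I,h_I)\simeq\Theta(\Be\Sp V_I)|_\Lambda$, naturally in $I$. Together with \eqref{eq:W} this yields $\mathbf F_f\simeq\Sigma^k\Theta(\Be X)$ on $\Lambda$ for some $k$. Increasing $N$ by one increases $k$ by two, and the optional suspension changes its parity. So all large $k$ occur.
\end{proof}

We now turn to torsion objects. The next proposition says that weights, which obstruct the lifting of maps over $\QQ$, impose no condition on them.

\begin{prp}\label{prp:lift}
Let $A,X\in\SHf(U)$, with $A$ torsion. Then $[A(q),X]\to[\Be A,\Be X]$ is bijective for $q\ll0$.
\end{prp}

\begin{proof}
Let $Z\in\SH({\rm Spec}\,\CC)$ be the direct image of $\mathcal Hom(A,X)$. It is torsion, and $[A(q),X]=[\one,Z(-q)]$. By Theorem \ref{thm:Ay}, $Z$ is compact and $\Be Z\simeq\Map(\Be A,\Be X)$. By compactness, $Z(-q)$ is effective for $q\ll0$. Now apply Theorem \ref{thm:Le}.
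\end{proof}

Let $\A(U)\subset\D(U)$ be the full subcategory of objects equivalent to $\Be A$ for some torsion object $A\in\SHf(U)$. By Proposition \ref{prp:lift} it is a triangulated subcategory.

\begin{prp}\label{prp:dense}
Every torsion object $K\in\D(U)$ is a retract of an object of $\A(U)$. If $K$ is locally constant, this object can be chosen locally constant.
\end{prp}

\begin{proof}
First let $K$ be locally constant with stalk $K_0$. The ring $[K_0,K_0]$ is finite, so the $T_i$ generate a finite group. On the corresponding finite \'etale Galois covering $U_1\to U$, the local system $K$ becomes constant. Let $U_i$ be the $i$-fold fiber power of $U_1$ over $U$. For $i\ge1$ we have
\[
K\wedge\Be(\Sp U_i)\simeq\Be(K_0\wedge\Sp U_i)\in\A(U).
\]
The \v Cech nerve exhibits $K$ as the colimit of the semi-simplicial object with these terms. Its finite skeleta are locally constant and lie in $\A(U)$. By compactness, $K$ is a retract of one of them.

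In general, let $j\colon U'\to U$ be a Zariski open set on which $K$ is locally constant. Then $j_!j^*K$ is a retract of an object of $\A(U)$ by the first case. The cofiber of $j_!j^*K\to K$ is a finite sum of skyscraper sheaves. The one at $b$ is the realization of $K_b\wedge\cof(\Sp(U\setminus\{b\})\to\one)$, so it lies in $\A(U)$. Since the retracts of objects of $\A(U)$ form a triangulated subcategory, the assertion follows.
\end{proof}

\section{Monodromy at infinity and ideal classes}\label{sec:4}

In this section we classify the monodromies $\Phi_f^\infty$ and $\Phi_f^b$. We begin with the restriction that they satisfy.

\begin{thm}\label{thm:nec}
Let $f$ be a non-constant polynomial and $b\in\CC\cup\{\infty\}$. Let $t$ act on $H_*(F;\ZZ)$ by $\Phi_f^b$. Then $H_j(F;\ZZ)\in\N$ for all $j$, and $\sigma(H_*(F;\ZZ))=0$.
\end{thm}

\begin{proof}
Choose a smooth projective compactification $j\colon\CC^n\setminus f^{-1}(b)\to\overline X$ such that its boundary $D$ is a simple normal crossing divisor and $f$ extends to $g\colon\overline X\to\PP^1$. Let $\psi$ be the nearby cycle functor of $g$ at $b$. Since $g$ is proper,
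\[
H_c^*(F;\ZZ)\simeq H^*(g^{-1}(b);\psi(j_!\ZZ))
\]
compatibly with the monodromy.

Let $x\in g^{-1}(b)$. If $x$ lies on a component of $D$ not contained in $g^{-1}(b)$, the stalk of $\psi(j_!\ZZ)$ at $x$ vanishes. Otherwise it is the cohomology of the Milnor fiber of a monomial $z_1^{N_1}\cdots z_s^{N_s}$. Up to homotopy, this fiber is a disjoint union of $m=\gcd(N_1,\dots,N_s)$ tori, and the monodromy is a translation which permutes them cyclically. So each cohomology group of the stalk is a direct sum of copies of $P_m$.

Triangulate $g^{-1}(b)$ compatibly with the strata of $D$. On each open simplex, the cohomology sheaves of $\psi(j_!\ZZ)$ are constant sheaves of $\ZZ[t]$-modules. By the filtration by skeleta, the groups $H_c^i(F;\ZZ)$ lie in $\N$, and their alternating sum is a combination of the $[P_m]$. Poincar\'e duality $H_j(F;\ZZ)\simeq H_c^{2n-2-j}(F;\ZZ)$ completes the proof.
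\end{proof}

Comparing characteristic polynomials gives the coefficients in \eqref{eq:intro}. The same proof, applied to the fiber of a resolution over a point, shows that $\sigma$ vanishes on the integral cohomology of the Milnor fiber of any hypersurface germ.

\begin{thm}\label{thm:main}
Let $Y$ be a finite pointed CW complex and $T\colon Y\to Y$ a pointed homotopy equivalence. The following conditions are equivalent.
\begin{enumerate}
\item[\rm(i)] There are a polynomial $f$, a point $b\in\CC\cup\{\infty\}$, an integer $k\ge0$ and a homotopy equivalence $F\simeq\Sigma^kY$ under which $\Phi_f^b$ is homotopic to $\Sigma^kT$.
\item[\rm(ii)] The eigenvalues of $T$ on $H_*(Y;\CC)$ are roots of unity, and $\sigma(H_*(Y;\ZZ))=0$.
\item[\rm(iii)] For every sufficiently large $k$ there are a polynomial $f$ of degree at most $3$ and a homotopy equivalence $F\simeq\Sigma^kY$ under which $\Phi_f^\infty$ and $\Phi_f^0$ are homotopic to $\Sigma^kT$. Moreover $\Phi_f^b$ is homotopic to the identity for all $b\in\CC^*$.
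\end{enumerate}
\end{thm}

Let $\Q$ be the category of local systems of finite spectra on $\CC^*$ whose homology groups lie in $\N$. For $Y\in\Q$ we write $\sigma(Y)=\sigma(H_*(Y;\ZZ))$. Let $S_m\to\Gm$ be the covering $z\mapsto z^m$, and let $\T\subset\SHf(\Gm)$ be the stable subcategory generated by the objects $\Sp S_m(q)$. It is closed under $\wedge$. The homology of $\Be(\Sp S_m)$ is $P_m$. Hence $\Be X\in\Q$ and $\sigma(\Be X)=0$ for all $X\in\T$.

\begin{lem}\label{lem:rat}
For each $Y\in\Q$ there are $X\in\T$ and a map $\Be X\to Y$ which is a rational equivalence.
\end{lem}

\begin{proof}
It suffices to find $X$ with $(\Be X)_\QQ\simeq Y_\QQ$, since we can then clear denominators. As $\QQ[t^{\pm1}]$ is a principal ideal domain, $Y_\QQ$ is a finite sum of shifts of modules
\[
\QQ[t]/(c_d^{\,k})\simeq\QQ[t]/(c_d)\otimes_\QQ\QQ[t]/(t-1)^k ,
\]
where $c_d$ is the $d$-th cyclotomic polynomial. We realize the two factors separately.

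Let $I$ run through the sets of primes dividing $d$, and let $p_I$ be the product of the elements of $I$. The objects $\Sp S_{d/p_I}$ form a cube. Its rational realization is the tensor product of the surjections $\QQ[\ZZ/p^a]\to\QQ[\ZZ/p^{a-1}]$, where $p^a$ exactly divides $d$. So its total fiber realizes $\QQ[t]/(c_d)$.

The coordinate of $\Gm$ defines a map $\one\to\Sigma\one(1)$ in $\SH(\Gm)$, whose realization is a generator of $H^1(\CC^*;\QQ)$. Its fiber $L$ is an extension of $\one$ by $\one(1)$, and $(\Be L)_\QQ\simeq\QQ[t]/(t-1)^2$. Hence $\Sym^{k-1}(L_\QQ)$ realizes $\QQ[t]/(t-1)^k$. This symmetric power has a finite filtration with quotients $\Sym^i(\one(1)_\QQ)$, $0\le i<k$. The switch map of $\one(1)\wedge\one(1)$ is multiplication by $\langle-1\rangle$, which is the identity because $-1$ is a square. So these quotients are the objects $\one(i)_\QQ$. Finally, $[X_\QQ,X'_\QQ]=[X,X']\otimes\QQ$ for compact objects, so the rationalizations of objects of $\T$ are closed under extensions. Thus $\Sym^{k-1}(L_\QQ)$ is one of them.
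\end{proof}

\begin{lem}\label{lem:tors}
Let $K\in\Q$ be torsion, and assume that $\sum_j(-1)^j[H_j(K;\ZZ)]=0$ in $K_0(\N)$. Then $K\in\A(\Gm)$.
\end{lem}

\begin{proof}
Let $\Q_{\rm tor}\subset\Q$ be the subcategory of torsion objects. We shall construct a homomorphism $\mu\colon K_0(\N_{\rm fin})\to K_0(\Q_{\rm tor})$ such that
\begin{equation}\label{eq:mu}
[K']=\sum_j(-1)^j\mu(H_j(K';\ZZ))\qquad\text{for all }K'\in\Q_{\rm tor}.
\end{equation}

For a torsion-free module $L\in\N$, let $\Sph_L\in\Q$ be the wedge of zero-dimensional spheres with homology $L$. It is unique up to equivalence. By \eqref{eq:map}, if $Y\in\Q$ has no homology in negative degrees, then every $\ZZ[t]$-linear map $L\to H_0(Y;\ZZ)$ is induced by a map $\Sph_L\to Y$.

Suppose that $u,u'\colon\Sph_{L_1}\to\Sph_{L_0}$ both induce a given inclusion $L_1\subset L_0$ of finite index. Since $\pi_1\Sph=\ZZ/2$, \eqref{eq:map} shows that $2u=2u'$. In $K_0(\Q_{\rm tor})$ we have $[\cof2u]=[\cof u]+[\Sph_{L_0}/2]$, and likewise for $u'$. Hence $[\cof u]=[\cof u']$.

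Let $H\in\N_{\rm fin}$. Write $H=L_0/L_1$ with $L_0\in\N$ torsion-free, and set $\mu(H)=[\cof u]$. Let $M\in\Q_{\rm tor}$ be any object whose homology is $H$, placed in degree $0$. The surjection $L_0\to H$ lifts to a map $\Sph_{L_0}\to M$, whose fiber is $\Sph_{L_1}$. Hence $[M]=[\cof u]$. In particular, $\mu(H)$ does not depend on the presentation of $H$. For $L_1\subset L'\subset L_0$, we can take for $u$ a composite $\Sph_{L_1}\to\Sph_{L'}\to\Sph_{L_0}$. This shows that $\mu$ is additive in short exact sequences.

We prove \eqref{eq:mu} by induction on the length of the range of degrees in which $K'$ has homology. After a shift, this range is $[0,d]$, and the case $d=0$ has just been treated. Let $d\ge1$, and choose $\Sph_L\to K'$ surjective on $H_0$. If $\nu$ kills $K'$, this map factors through $M=\Sph_L/\nu$. The cofiber of $M\to K'$ has its homology in degrees $[1,d]$. Both sides of \eqref{eq:mu} are additive in cofiber sequences, so the formula for $K'$ follows.

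By \eqref{eq:mu}, the hypothesis and Lemma \ref{lem:K}, $[K]$ is a linear combination of classes $\mu(P_m/bP_m)$. The element $b\in P_m$ acts on $\Sp S_m$ through the deck transformations. It divides a positive integer in $P_m$, so its cofiber is a torsion object of $\SHf(\Gm)$. The realization of this cofiber has class $\mu(P_m/bP_m)$. Hence $[K]$ comes from $K_0(\A(\Gm)\cap\Q_{\rm tor})$. By Proposition \ref{prp:dense}, Theorem \ref{thm:Tho} applies to $\A(\Gm)\cap\Q_{\rm tor}\subset\Q_{\rm tor}$, and gives $K\in\A(\Gm)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Clearly (iii) implies (i). Since $\ZZ=P_1$, reduced and unreduced homology have the same class $\sigma$, and suspension changes only its sign. So (i) implies (ii) by Theorem \ref{thm:nec}.

Assume (ii). We write $Y\in\Q$ also for the local system with stalk $\Sigma^\infty Y$ and monodromy $T$. Take $\Be X\to Y$ as in Lemma \ref{lem:rat}, and let $K$ be its fiber. Then $K$ is torsion and $\sigma(K)=\sigma(\Be X)-\sigma(Y)=0$. Thus $\sum_j(-1)^j[H_j(K;\ZZ)]$ is a combination of the $[P_m]$. It vanishes after tensoring with $\QQ$, so it is zero.

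By Lemma \ref{lem:tors}, $K\simeq\Be A$ for a torsion object $A\in\SHf(\Gm)$. By Proposition \ref{prp:lift}, the map $K\to\Be X$ is the realization of a map $A(q)\to X$. The cofiber $X'\in\SHf(\Gm)$ of this map satisfies $\Be X'\simeq Y$.

Let $j\colon\Gm\to\Af^1$ be the inclusion. Then $j_\sharp X'\in\SHf(\Af^1)$ realizes $j_!Y$. Local systems on $\CC^*$ are modules over the commutative ring spectrum $\Sph[t^{\pm1}]$. In these terms, the restriction of $j_!Y\to p^*p_\sharp j_!Y$ to $\CC^*$ is the map
\[
Y\longrightarrow Y\wedge_{\Sph[t^{\pm1}]}\Sph=\cof(t-1\colon Y\to Y).
\]
Therefore $\Theta(j_!Y)|_{\CC^*}\simeq\Sigma Y$. By Theorem \ref{thm:real}, for every large $k$ there is a polynomial $f$ of degree at most $3$, with $F$ simply connected, such that $\mathbf F_f\simeq\Sigma^kY$ outside a finite set. As the right hand side is a local system on all of $\CC^*$, this proves (iii) in the stable homotopy category.

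The spaces $F$ and $\Sigma^kY$ are simply connected and have the same homology. So they are $(k-1)$-connected, and have the homotopy type of complexes of dimension at most $k+\dim Y+1$. For $k\ge\dim Y+3$, the Freudenthal theorem shows that stable homotopy classes of maps between them desuspend uniquely. This proves (iii).
\end{proof}

\begin{cor}\label{cor:hom}
Let $H_*$ be a finitely generated graded abelian group with an automorphism $t$. There are a polynomial $f$ and an integer $k$ with
\[
(\widetilde H_{*+k}(F;\ZZ),\Phi_f^\infty)\simeq(H_*,t)
\]
if and only if all $H_j$ lie in $\N$ and $\sigma(H_*)=0$. In particular, every non-zero $H\in\N$ is the first non-zero reduced homology group of the generic fiber of a polynomial, with its monodromy at infinity.
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:main} to a wedge of Moore spaces. For the last assertion, place $H$ in two consecutive degrees.
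\end{proof}

\begin{exa}
We show directly that the condition $\sigma=0$ is not empty. Put $\zeta=e^{2\pi i/23}$ and $R=\ZZ[\zeta,1/23]$. Let $H\in\N$ be a module on which $t$ has finite order, and let $t'$ be the $23$-primary component of $t$. The functor
\[
H\longmapsto H[1/23]\big/c_{23}(t')H[1/23]
\]
to $R$-modules is exact, and sends each $P_m$ to a free module. By d\'evissage it defines a homomorphism $\SSF\to\Cl(R)=\Cl(\ZZ[\zeta])$.

Now $2$ has order $23$ modulo $47$. The ideal $\mathfrak p=(47,\zeta-2)\subset\ZZ[\zeta]$ is not principal. Indeed, its norm to $\QQ(\sqrt{-23})$ is an ideal of norm $47$, and $a^2+23b^2=4\cdot47$ has no integral solution. Hence $\sigma(\ZZ[\zeta]/\mathfrak p)\ne0$. So no polynomial has total reduced homology $\widetilde H_*(F;\ZZ)=\ZZ/47$ with monodromy $2$. On the other hand, the modules
\[
P_{23}/(t-2)=\ZZ/(2^{23}-1),\qquad P_2/(24-23t)=\ZZ/47,
\]
with monodromies $2$ and $-1$, have $\sigma=0$ and do occur.

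Similarly, let $t$ act on the lattice $\mathfrak p$ by $\zeta$. Over $\QQ$, this is the monodromy of the germ $z^{23}$. But $\mathfrak p$ is not the vanishing cohomology of any isolated hypersurface singularity. Nor is it the middle homology, with its monodromy at infinity, of the generic fiber of any tame polynomial.
\end{exa}

\begin{exa}
Let $Y=S^2\vee S^3$, and let $T$ be the identity plus the Hopf map $S^3\to S^2$. Theorem \ref{thm:main} gives a polynomial whose monodromy at infinity is trivial on integral homology but is not homotopic to the identity.
\end{exa}

\section{Global monodromy with finite image}\label{sec:5}

In this section we prescribe the monodromy around several points at once. Let $B=\{b_1,\dots,b_r\}\subset\CC$ with $r\ge1$, and put $U=\CC\setminus B$. Choose a distinguished system of paths, that is, simple paths from a base point to the $b_i$ which meet only at the base point. They define free generators $\gamma_1,\dots,\gamma_r$ of $\pi=\pi_1(U)$. We identify $\pi$-modules with local systems on $U$.

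\begin{dfn}
A $\pi$-module $M$ \emph{comes from a polynomial} if there are $f$ and $j$ such that, outside a finite subset of $\CC$, the local system $c\mapsto\widetilde H_j(f^{-1}(c);\ZZ)$ is isomorphic to $M$. A \emph{vanishing cycle decomposition} of $M$ is a decomposition of abelian groups $M=M_1\oplus\dots\oplus M_r$ with $(\gamma_i-1)M\subset M_i$ for all $i$.
\end{dfn}

\begin{thm}\label{thm:finite}
Let $M$ be a $\pi$-module which is finitely generated over $\ZZ$, and assume that $\pi$ acts on $M\otimes\QQ$ through a finite group. Then $M$ comes from a polynomial if and only if it has a vanishing cycle decomposition. In this case the polynomial can be chosen of degree at most $3$, with $\widetilde H_i(F;\ZZ)=0$ for $i<j$.
\end{thm}

\begin{proof}
The necessity is known (\cite{Broughton}, \cite{N-N}, \cite{D-N}), and we recall the argument. Enlarge $B$ so that it contains $B_f$ and the exceptional set of the definition, and extend the system of paths after a small perturbation. For $b$ in the enlarged set, let $\Delta_b$ be a small disk around $b$ together with its path. Since $\CC^n$ is contractible, excision gives
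\[
\widetilde H_j(F;\ZZ)\simeq H_{j+1}(\CC^n,F;\ZZ)\simeq\bigoplus_bH_{j+1}(f^{-1}(\Delta_b),F;\ZZ).
\]
The summand of $b$ is the kernel of $\widetilde H_j(F;\ZZ)\to\widetilde H_j(f^{-1}(\Delta_b);\ZZ)$, so it contains the image of $\gamma_b-1$. We absorb the summands of the added points into $M_1$.

Conversely, let a vanishing cycle decomposition be given. Let $Y_i$ be a Moore spectrum with homology $M_i$ in degree $0$, and let $\iota_i\colon Y_i\to Y=\bigoplus_iY_i$ be the inclusion. Choose $\kappa_i\colon Y\to Y_i$ inducing $\gamma_i-1$. The equivalences $T_i=1+\iota_i\kappa_i$ make $Y$ a local system on $U$ with homology $M$.

From now on, $j\colon U\to\CC$ and $\epsilon_i\colon\{b_i\}\to\CC$ denote the inclusions. We have $\epsilon_i^*j_*Y=\fib(\iota_i\kappa_i)$, and this spectrum receives a natural map from $A_i=\fib(\kappa_i)$. Define $\Y\in\D(\CC)$ as the fiber product of
\begin{equation}\label{eq:glue}
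j_*Y\longrightarrow\bigoplus_i\epsilon_{i*}\epsilon_i^*j_*Y\longleftarrow\bigoplus_i\epsilon_{i*}A_i .
\end{equation}

We claim that $p_\sharp\Y=0$. The cofiber sequence $j_!Y\to\Y\to\bigoplus_i\epsilon_{i*}A_i$ shows that $p_\sharp\Y$ is the cofiber of a map $\bigoplus_i\Sigma A_i\to p_\sharp j_!Y$. By Poincar\'e duality on a small circle around $b_i$, its $i$-th component is, up to sign,
\[
\Sigma A_i=\cof(\kappa_i)\longrightarrow\cof(\iota_i\kappa_i)\longrightarrow p_\sharp j_!Y .
\]
By \eqref{eq:coinv}, the sum of these maps is the map
\[
\cof\Bigl(\bigoplus_iY\to\bigoplus_iY_i\Bigr)\longrightarrow\cof\Bigl(\bigoplus_iY\to Y\Bigr)
\]
induced by the equivalence $(\iota_i)_i\colon\bigoplus_iY_i\to Y$. This proves the claim. Hence $\Theta(\Y)\simeq\Sigma\Y$.

Next we show that $\Y_\QQ$ is the realization of a compact object $X_0\in\SH(\Af^1)_\QQ$. Let $U_1\to U$ be the Galois covering defined by the finite image $G$ of $\pi$. As $M\otimes\QQ$ is a summand of a free $\QQ[G]$-module, it is the realization of a retract $\mathsf M$ of a finite sum of copies of $(\Sp U_1)_\QQ$. Complete $U_1$ to a smooth curve which is finite over $\Af^1$. Proper base change and purity on this curve show that $\epsilon_i^*j_*\mathsf M$ is a retract of a finite sum of copies of $\one_\QQ\oplus\Sigma^{-1}\one(-1)_\QQ$. Therefore every element of $\pi_0$ of its realization comes from a map out of $\one_\QQ$, and every element of $\pi_{-1}$ comes from a map out of $\Sigma^{-1}\one(-1)_\QQ$. The homotopy groups of $(A_i)_\QQ$ lie in degrees $0$ and $-1$. So $(A_i)_\QQ\to\epsilon_i^*j_*Y_\QQ$ is the realization of a map
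\[
\one_\QQ^{\oplus\alpha_i}\oplus\Sigma^{-1}\one(-1)_\QQ^{\oplus\beta_i}\longrightarrow\epsilon_i^*j_*\mathsf M .
\]
We form the fiber product \eqref{eq:glue} with these motivic data and obtain $X_0$.

The rationalizations of objects of $\SHf(\Af^1)$ form a triangulated subcategory, and every compact object of $\SH(\Af^1)_\QQ$ is a retract of one of them. By Theorem \ref{thm:Tho}, for odd $N$ there is $X\in\SHf(\Af^1)$ with $X_\QQ\simeq X_0\oplus\Sigma^NX_0$. Clearing denominators, we obtain a map $\Be X\to\Y\oplus\Sigma^N\Y$ whose fiber $K$ is torsion. By Proposition \ref{prp:dense} and Theorem \ref{thm:Tho}, for odd $N'$ we have $K\oplus\Sigma^{N'}K\simeq\Be A$ with $A\in\SHf(\Af^1)$ torsion.

Consider the map $\Be A\to\Be X$ which is the given map on $K$ and zero on $\Sigma^{N'}K$. By Proposition \ref{prp:lift} it lifts to a map $A(q)\to X$. The cofiber $X'$ of this lift satisfies
\[
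\Be X'\simeq\Y\oplus\Sigma^N\Y\oplus\Sigma^{N'+1}K .
\]
Choose first $N$ and then $N'$ so large that $\Theta$ of the last two summands has stalk homology only in degrees $\ge2$. Outside a finite set, the homology of $\Theta(\Be X')$ then vanishes in degrees $\le0$ and is $M$ in degree $1$. Theorem \ref{thm:real} for $X'$ completes the proof.
\end{proof}

\begin{exa}
Let $\gamma_1,\dots,\gamma_r$ act as the simple reflections of a Weyl group of rank $r$, with simple roots $\alpha_1,\dots,\alpha_r$. The root lattice has the vanishing cycle decomposition $\bigoplus_i\ZZ\alpha_i$. So it comes from a polynomial, also when the root system is not simply laced. The weight lattice of type $A_r$, $r\ge2$, does not. Indeed, each $M_i$ would have rank one and contain the primitive vector $\alpha_i$, and the weight lattice would equal the root lattice.
\end{exa}

\begin{rem}\label{rem:open}
Our constructions give no bound on the number of variables, and do not control the critical locus of $f$. We therefore do not classify the monodromies for a fixed $n$, or those of tame polynomials. For Milnor monodromies of germs we have proved only the necessity of $\sigma=0$. Theorem \ref{thm:main} covers representations of infinite image which factor through $\pi_1(\CC^*)$. For other representations of infinite image, the proof of Theorem \ref{thm:finite} applies whenever $\Y_\QQ$ is the realization of a compact rational motive, but we have no criterion for this.
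\end{rem}

\begin{thebibliography}{99}

\bibitem{ACampo}
A'Campo, N., La fonction z\^eta d'une monodromie, \textit{Comment. Math. Helv.}, \textbf{50} (1975), 233--248.

\bibitem{ADO}
Asok, A., Dubouloz, A. and \O stv\ae r, P. A., Geometric models for algebraic suspensions, arXiv:2112.08241.

\bibitem{AHW}
Asok, A., Hoyois, M. and Wendt, M., Affine representability results in $\Af^1$-homotopy theory, I: vector bundles, \textit{Duke Math. J.}, \textbf{166} (2017), 1923--1953.

\bibitem{Ayoub-1}
Ayoub, J., \textit{Les six op\'erations de Grothendieck et le formalisme des cycles \'evanescents dans le monde motivique I, II}, Ast\'erisque \textbf{314}, \textbf{315}, 2007.

\bibitem{Ayoub-2}
Ayoub, J., Note sur les op\'erations de Grothendieck et la r\'ealisation de Betti, \textit{J. Inst. Math. Jussieu}, \textbf{9} (2010), 225--263.

\bibitem{Broughton}
Broughton, S. A., Milnor numbers and the topology of polynomial hypersurfaces, \textit{Invent. Math.}, \textbf{92} (1988), 217--241.

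\bibitem{CDS}
Cohen, D. C., Denham, G. and Suciu, A. I., Torsion in Milnor fiber homology, \textit{Algebr. Geom. Topol.}, \textbf{3} (2003), 511--535.

\bibitem{DMSS}
Dimca, A., Maaref, F., Sabbah, C. and Saito, M., Dwork cohomology and algebraic $\mathcal D$-modules, \textit{Math. Ann.}, \textbf{318} (2000), 107--125.

\bibitem{D-N}
Dimca, A. and N\'emethi, A., On the monodromy of complex polynomials, \textit{Duke Math. J.}, \textbf{108} (2001), 199--209.

\bibitem{D-S}
Dimca, A. and Saito, M., Monodromy at infinity and the weights of cohomology, \textit{Compositio Math.}, \textbf{138} (2003), 55--71.

\bibitem{FdB}
Fern\'andez de Bobadilla, J., On homotopy types of complements of analytic sets and Milnor fibres, arXiv:0907.2176.

\bibitem{F-S}
Franks, J. and Shub, M., The existence of Morse--Smale diffeomorphisms, \textit{Topology}, \textbf{20} (1981), 273--290.

\bibitem{Lenstra}
Lenstra, H. W., Jr., Grothendieck groups of abelian group rings, \textit{J. Pure Appl. Algebra}, \textbf{20} (1981), 173--193.

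\bibitem{Levine}
Levine, M., A comparison of motivic and classical stable homotopy theories, \textit{J. Topol.}, \textbf{7} (2014), 327--362.

\bibitem{L-S}
Libgober, A. and Sperber, S., On the zeta function of monodromy of a polynomial map, \textit{Compositio Math.}, \textbf{95} (1995), 287--307.

\bibitem{M-T}
Matsui, Y. and Takeuchi, K., Monodromy zeta functions at infinity, Newton polyhedra and constructible sheaves, \textit{Math. Z.}, \textbf{268} (2011), 409--439.

\bibitem{M-T-2}
Matsui, Y. and Takeuchi, K., Monodromy at infinity of polynomial maps and Newton polyhedra (with an appendix by C. Sabbah), arXiv:0912.5144.

\bibitem{M-V}
Morel, F. and Voevodsky, V., $\Af^1$-homotopy theory of schemes, \textit{Publ. Math. IH\'ES}, \textbf{90} (1999), 45--143.

\bibitem{N-N}
Neumann, W. D. and Norbury, P., Vanishing cycles and monodromy of complex polynomials, \textit{Duke Math. J.}, \textbf{101} (2000), 487--497.

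\bibitem{Quillen}
Quillen, D., Higher algebraic $K$-theory I, \textit{Lecture Notes in Math.}, \textbf{341} (1973), 85--147.

\bibitem{T-T}
Takeuchi, K. and Tib\u ar, M., Monodromies at infinity of non-tame polynomials, arXiv:1208.4584.

\bibitem{Thomason}
Thomason, R. W., The classification of triangulated subcategories, \textit{Compositio Math.}, \textbf{105} (1997), 1--27.

\bibitem{Voevodsky}
Voevodsky, V., $\Af^1$-homotopy theory, \textit{Doc. Math.}, Extra Vol. ICM I (1998), 579--604.

\end{thebibliography}
\end{document}
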